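\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,cite,hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dd}{\mathsf{d}}
\def\pa{\partial}
\def\na{\nabla}
\def\eps{\varepsilon}
\def\div{\mathrm{div}\,}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Unconditional convergence of volume-preserving\\ thresholding schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thresholding is a time discretization of mean curvature flow which alternates a convolution with a pointwise selection of the phase. Its volume-preserving versions are the Ruuth--Wetton scheme for two phases and auction dynamics for several phases. Their convergence was known only under the assumption that no energy is lost in the limit. We remove this assumption in every dimension. For any number of phases, the limit is a varifold solution of volume-preserving mean curvature flow which satisfies a sharp energy dissipation inequality. For two phases, it is moreover an $L^2$-flow of integral varifolds. Following an idea of Jang and Mellet, we use convex duality to write the scheme as an equation with a forcing term concentrated on the interface. We then prove that a bound on this term makes the limit of the thresholding energies rectifiable, with quantized multiplicity.
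\end{abstract}

\noindent\textbf{Key words.} Thresholding, Singular limit, Volume-preserving mean curvature flow, Varifolds.

\smallskip
\noindent\textbf{MSC codes.} 53E10, 49Q20, 65M12.

\section{Introduction}

\subsection{The volume-preserving thresholding scheme}
Let $\T=\R^d/\mathbb Z^d$ with $d\ge2$. A \emph{partition} into $P\ge2$ phases is a measurable map $\chi$ with values in the canonical basis $\{\ee_1,\dots,\ee_P\}$ of $\R^P$. The surface tensions form a symmetric matrix $\sigma$ with zero diagonal and positive off-diagonal entries, the smallest of which is $\sigma_{\min}$. As in \cite{EO15,LO20}, we assume that
\begin{equation}\label{eq:sigma}
\begin{cases}
\sigma_{il}<\sigma_{ij}+\sigma_{jl}&\text{for distinct }i,j,l,\\
|y|_\sigma^2:=-y\cdot\sigma y>0&\text{for }y\ne0\text{ with }\sum_iy_i=0.
\end{cases}
\end{equation}
Equal surface tensions are admissible. We write $\langle\cdot,\cdot\rangle_\sigma$ for the scalar product associated with $|\cdot|_\sigma$.

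Let $G$ be the standard Gaussian on $\R^d$. Then $G_\eps=\eps^{-d}G(\cdot/\eps)$ is the heat kernel at time
\[h:=\eps^2/2 .\]
Fix volumes $m\in(0,1)^P$ with $\sum_im_i=1$. One step of the scheme takes a partition $\chi$ with $\int\chi=m$ to a partition
\begin{equation}\label{eq:scheme}
\chi'\in\argmin\Big\{\int_{\T}\tilde\chi\cdot\phi\,dx\;;\ \tilde\chi\text{ partition},\ \int_{\T}\tilde\chi\,dx=m\Big\},\qquad \phi:=\sigma\,G_\eps*\chi .
\end{equation}
Given $\chi^\eps_{\rm in}$, we let $\chi^\eps(t)$ be the $n$-th iterate for $t\in[nh,(n+1)h)$. Ties may be broken in any way.

Without the constraint, \eqref{eq:scheme} is the scheme of Merriman, Bence and Osher \cite{MBO94}, in the form of \cite{EO15}. With the constraint, it is the scheme of Ruuth and Wetton \cite{RW03} if $P=2$, and the auction dynamics of Jacobs, Merkurjev and Esedo\u glu \cite{JME18} in general. It is designed to approximate the \textbf{volume-preserving mean curvature flow}
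\begin{equation}\label{eq:flow}
V=H-\frac{\Lambda_i(t)-\Lambda_j(t)}{\sigma_{ij}}\,\nu_i\quad\text{on }\Sigma_{ij}(t),
\end{equation}
with balance of forces at the junctions. Here $\Sigma_{ij}$ is the interface between phases $i$ and $j$, $V$ and $H$ are its normal velocity and mean curvature vectors, $\nu_i$ is the inner normal of phase $i$, and $\Lambda(t)\in\R^P$ is a Lagrange multiplier.

\subsection{The scheme as an equation with a forcing term}
In their work on the elliptic-parabolic Patlak--Keller--Segel model, Jang and Mellet \cite{JM25} meet a density which minimizes a convex functional under a mass constraint. They express it through a Legendre transform evaluated at a shifted potential. The constraint then becomes a forcing term which lives on the transition layer. An $L^2$ estimate on this term lets them pass to a varifold limit with no assumption on the limit energy.

Problem \eqref{eq:scheme} has the same structure. The Legendre transform of the indicator function of the simplex is $p\mapsto\max_ip_i$, and there is a shift $\ell\in\R^P$ such that
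\begin{equation}\label{eq:dual}
\chi'\cdot(\phi-\ell)=\min_i(\phi_i-\ell_i)\quad\text{a.e.}
\end{equation}
With $\gamma:=\sqrt{2/\pi}$, we introduce the energy density, the rescaled Fenchel--Young gap and the rescaled multiplier:
\begin{equation}\label{eq:eg}
e:=\frac{\chi\cdot\phi}{\gamma\eps},\qquad
g:=\frac{2}{\gamma\eps h}\Big(\chi\cdot(\phi-\ell)-\min_i(\phi_i-\ell_i)\Big)\ge0,\qquad
\Lambda:=\frac{2\ell}{\gamma\eps}.
\end{equation}
We will see that the stress tensor $S$ of the energy solves
\[
\div S=\na(\Lambda\cdot\chi)+F,
\]
where, after averaging at scale $\eps$, the forcing term $F$ is controlled pointwise by $e$ and $g$ (Proposition \ref{prop:force}).

At this stage, \cite{JM25} has an Allen--Cahn equation and can apply the results of \cite{RS06,MR11}, valid for $d=2,3$. No such equation appears here, and a large part of this paper is devoted to a substitute for these results (Proposition \ref{prop:flat} and Theorem \ref{thm:static}).

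\subsection{$\Gamma$-convergence and the conditional results of \cite{LS17,K25}}
Esedo\u glu and Otto \cite{EO15} proved that the energy $E_\eps(\chi):=\int e\,dx$ $\Gamma$-converges to the weighted area $\sum_{i<j}\sigma_{ij}\Ha^{d-1}(\Sigma_{ij})$. The convergence of \eqref{eq:scheme} was proved by Laux and Swartz \cite{LS17} for $P=2$, and by Kr\"amer \cite{K25} for general $P$, also on weighted manifolds. Both theorems assume that
\begin{equation}\label{eq:assumption}
\lim_{\eps\to0}\int_0^TE_\eps(\chi^\eps(t))\,dt=\int_0^T\sum_{i<j}\sigma_{ij}\Ha^{d-1}(\Sigma_{ij}(t))\,dt ,
\end{equation}
where $\Sigma_{ij}(t)$ are the interfaces of the limit. Only the inequality $\ge$ follows from $\Gamma$-convergence. Energy could be lost through interfaces that collapse onto each other, or through small regions where the phases are finely mixed.

\emph{Our aim is to prove the convergence of \eqref{eq:scheme} without \eqref{eq:assumption}.} We show that fine mixtures carry no energy in the limit, and we record collapsed interfaces as multiplicity.

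\section{Preliminaries and main results}

\subsection{Well-posedness}
For a quantity $X$ attached to $\chi$, we write $X'$ for the same quantity attached to $\chi'$, and $\dot X:=(X'-X)/h$. We set
\[
u:=G_{\eps/\sqrt2}*\chi,\qquad q:=\frac{\eps}{2\gamma}|\dot u|_\sigma^2,\qquad D:=\int_{\T}(g+q)\,dx .
\]
The following standard facts (see \cite{EO15,JME18}) are proved in Appendix \ref{app:wp}.

\begin{proposition}\label{prop:wp}
Problem \eqref{eq:scheme} has a solution. There is $\ell\in\R^P$ with $\ell\cdot m=0$ and $|\ell|\le C(\sigma)$ such that every solution satisfies \eqref{eq:dual}. Moreover,
\begin{equation}\label{eq:diss}
E_\eps(\chi')+hD=E_\eps(\chi).
\end{equation}
\end{proposition}

\subsection{Basic definitions}
For a partition of finite perimeter, $\Sigma_{ij}$ is the intersection of the reduced boundaries of phases $i$ and $j$, and $\Sigma=\bigcup_{i<j}\Sigma_{ij}$. At $\Ha^{d-1}$-a.e.\ point, the blow-up of the partition is either constant or made of two half-spaces \cite[Theorem 4.17]{AFP}. A time-dependent partition $\chi\in BV_{loc}((0,\infty)\times\T)$ has \emph{normal velocity} $V$ if $V$ is normal to $\Sigma(t)$ and $\pa_t\chi+V\cdot\na\chi=0$ as measures.

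Let $\mu$ be a Radon measure and $b$ a measurable field of nonnegative symmetric matrices of trace one. Diagonalizing $b=\sum_kb_k\,n_k\otimes n_k$, we identify $(\mu,b)$ with the $(d-1)$-varifold $\mu\otimes\sum_kb_k\delta_{n_k^\perp}$. It has \emph{bounded first variation} if $\div((I-b)\mu)$ is a finite measure, and \emph{mean curvature} $H$ if this measure is $H\mu$.

We use Allard's rectifiability theorem \cite[5.5]{A72} (see also \cite[\S40, \S42]{S83}): \emph{if the first variation is bounded, then the $(d-1)$-density $\theta$ of $\mu$ exists and is finite $\mu$-a.e., so that $\mu\ll\Ha^{d-1}$, and the varifold is rectifiable on $\{\theta>0\}$.} The last statement means that this set is rectifiable, and that on it $\mu=\theta\Ha^{d-1}$ and $b=\nu\otimes\nu$, with $\nu$ the unit normal.

\begin{defn}[$L^2$-flow \cite{MR08}]
Let $\mu=\mu_t\,dt$, where for a.e.\ $t$ the measure $\mu_t$ is rectifiable with integer multiplicity and has mean curvature in $L^2(\mu_t)$. It is an $L^2$-flow with velocity $v\in L^2_{loc}(\mu;\R^d)$ if $v$ is normal $\mu$-a.e.\ and, for every $T>0$,
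\begin{equation}\label{eq:L2flow}
\Big|\int(\pa_t\zeta+v\cdot\na\zeta)\,d\mu\Big|\le C_T\|\zeta\|_\infty\qquad\text{for all }\zeta\in C^1_c((0,T)\times\T).
\end{equation}
\end{defn}

\subsection{Main results}
We write $\mu^\eps_t:=e\,dx$, $\Lambda^\eps(t)$ and $D^\eps(t)$ for the quantities attached to $\chi^\eps(t)$. Our first result holds for any number of phases.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $P\ge2$. Assume \eqref{eq:sigma}, $\int\chi^\eps_{\rm in}=m$ and $E_0:=\sup_\eps E_\eps(\chi^\eps_{\rm in})<\infty$. Every sequence $\eps\to0$ has a subsequence along which the following holds.
\begin{itemize}
\item[(A)] $\chi^\eps(t)\to\chi^0(t)$ in $L^1(\T)$, locally uniformly in $t\ge0$. The limit belongs to $C^{0,1/2}([0,\infty);L^1)$ and to $BV_{loc}((0,\infty)\times\T)$, and has a normal velocity $V$. Each $\chi^0(t)$ is a partition of finite perimeter with volumes $m$.
\item[(B)] $E_\eps(\chi^\eps(t))\to E(t)$ for all $t\ge0$, and $\mu_t^\eps\,dt\rightharpoonup\mu=\mu_t\,dt$. For a.e.\ $t$:
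\begin{itemize}
\item[(B.i)] $\mu_t(\T)=E(t)$, and $\mu_t$ is the weight of a varifold with mean curvature $H$. We have $H\in L^2(\mu\llcorner(0,T)\times\T)$ for all $T$.
\item[(B.ii)] This varifold is rectifiable on $\Sigma(t)$, with multiplicity $\theta\ge\sigma_{ij}$ on $\Sigma_{ij}(t)$.
\end{itemize}
\item[(C)] $\Lambda^\eps\rightharpoonup\Lambda$ in $L^2(0,T)$ for all $T$. Set
\[
v:=H-\frac{\Lambda_i-\Lambda_j}{\theta}\,\nu_i,\quad\vartheta:=\frac{\sigma_{ij}}\theta\quad\text{on }\Sigma_{ij}(t),\qquad v:=H,\quad\vartheta:=0\quad\text{off }\Sigma(t).
\]
\begin{itemize}
\item[(C.i)] The law \eqref{eq:flow} holds $\mu$-a.e.\ on $\{\vartheta=1\}$.
\item[(C.ii)] For all $0\le t_1<t_2$,
\begin{equation}\label{eq:EDI}
E(t_2)+\int_{t_1}^{t_2}\!\!\int|v|^2\,d\mu_t\,dt+\frac12\int_{t_1}^{t_2}\!\!\int_{\{0<\vartheta<1\}}\frac{\vartheta^2|V-v|^2}{1-\vartheta^2}\,d\mu_t\,dt\le E(t_1).
\end{equation}
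\end{itemize}
\end{itemize}
\end{theorem}

For the Ruuth--Wetton scheme we obtain more.

\begin{theorem}\label{thm:two}
If in addition $P=2$ and $\sigma_{12}=1$, the subsequence can be chosen so that:
\begin{itemize}
\item[(A)] $\mu^\eps_t\rightharpoonup\mu_t$ for all $t\ge0$. For a.e.\ $t$, the measure $\mu_t$ is rectifiable with integer multiplicity $\theta$, which is odd a.e.\ on $\Sigma(t)$ and even a.e.\ elsewhere.
\item[(B)] $(\mu_t)_{t>0}$ is an $L^2$-flow with velocity $v$, and for a.e.\ $t$
\[
V=H-\frac{\Lambda_1(t)-\Lambda_2(t)}{\theta}\,\nu_1\qquad\Ha^{d-1}\text{-a.e.\ on }\Sigma(t).
\]
\end{itemize}
\end{theorem}

We add some comments on these statements.
\begin{itemize}
\item[(i)] If \eqref{eq:assumption} holds, then $\vartheta=1$ $\mu$-a.e.\ on $(0,T)\times\T$, and (C.i) is the distributional form of \eqref{eq:flow}, as obtained in \cite{LS17} for $P=2$. The balance of forces at junctions is contained in (B.i).
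\item[(ii)] By the Cauchy--Schwarz inequality, (C) implies the De Giorgi type inequality
\[
E(T)+\frac12\int_0^T\!\!\int\vartheta^2|V|^2\,d\mu_t\,dt+\frac12\int_0^T\!\!\int|v|^2\,d\mu_t\,dt\le E(0).
\]
This is the kind of inequality that defines the varifold solutions of \cite{HL25}. For $P=2$, give the normals $\pm\nu_1$ the weights $(1\pm\vartheta)/2$. The limit is then a varifold solution in the sense of Poiatti \cite{P25}, a class in which weak-strong uniqueness is known.
\item[(iii)] We do not prove \eqref{eq:assumption} itself. For $P\ge3$ we also do not exclude oscillations of $\mu^\eps_t$ in time. In that case we therefore do not claim that the multiplicity of $\mu_t$ is quantized, and on $\{0<\vartheta<1\}$ we control $V-v$ only through \eqref{eq:EDI}. The one ingredient that we have only for $P=2$ is Lemma \ref{lem:work}.
\end{itemize}

The integrality in Theorem \ref{thm:two} comes from the following time-independent result. It is a counterpart, for thresholding energies, of the theorem of R\"oger and Sch\"atzle \cite{RS06}.

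\begin{theorem}\label{thm:static}
Let $d,P\ge2$ and assume \eqref{eq:sigma}. Along a sequence $\eps\to0$, let $\chi^\eps$ be partitions and $\ell^\eps\in\R^P$ vectors such that the quantities \eqref{eq:eg} satisfy
\begin{equation}\label{eq:bounded}
\sup_\eps\Big(|\Lambda|+\int_{\T}(e+g)\,dx\Big)<\infty,\qquad \chi^\eps\to\chi^0\text{ in }L^1,\qquad e\,dx\rightharpoonup\mu .
\end{equation}
Then $\mu$ is the weight of a rectifiable varifold with bounded first variation. At $\mu$-a.e.\ point its multiplicity has the form
\begin{equation}\label{eq:chain}
\theta=\sigma_{i_0i_1}+\sigma_{i_1i_2}+\dots+\sigma_{i_{N-1}i_N},
\end{equation}
where $i_0$ and $i_N$ are the phases of $\chi^0$ on the two sides of the tangent plane.
\end{theorem}

\subsection{A brief review of the literature}
For two phases and no constraint, thresholding obeys a comparison principle, which gives its convergence to the viscosity solution \cite{E93,BG95}. This principle is lost with a volume constraint or with more phases. The variational approach of \cite{EO15} led to the conditional theorems of Laux and Otto \cite{LO16,LO20}, and then to \cite{LS17,K25}, which are the closest earlier results. Fuchs and Laux \cite{FL22} verified \eqref{eq:assumption} for mean convex sets and the unconstrained two-phase scheme. We know of no earlier unconditional result for \eqref{eq:scheme}.

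Unconditional results exist for other approximations. Takasao \cite{T17,T23} and Chiesa and Takasao \cite{CT25} treat nonlocal Allen--Cahn equations, and Theorem \ref{thm:two} yields the same notion of solution as \cite{T17,T23,JM25}. Without constraint, Laux and Takasao \cite{LT26} treat a weakly coupled Allen--Cahn system, and De Gennaro and Stuvard \cite{DS26} treat the Almgren--Taylor--Wang scheme.

Besides the strategy of \cite{JM25}, we borrow several ideas. The subadditivity in Lemma \ref{lem:basic} is from \cite{EO15}. Bounds on the multiplier were proved in \cite{LS17,KL24}, and a localized energy identity appears in \cite{LO20}. Our stress tensor is of Irving--Kirkwood type \cite{IK50}. Serre \cite{S18} tested positive tensors of bounded divergence against optimal transport maps, and Lemma \ref{lem:collapse} is a Lipschitz variant of this device. Projections and non-concentration estimates for matrix fields have been used to prove Michael--Simon inequalities by De Philippis and Pigati, following Almgren; see also \cite{FT26,DGPR26}. The proof of \eqref{eq:chain} follows the plan of Allard \cite{A86}, which De Rosa and Pigati \cite{DP25} adapted to phase transitions.

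\section{Proof of the main results}
Functions on $\T$ are seen as periodic functions on $\R^d$. Unless stated otherwise, integrals in $x$ are over $\T$ and integrals in $y,z$ are over $\R^d$. Constants do not depend on $\eps$, and we often drop the superscript $\eps$.

\subsection{Phase separation}
Let $K(x)=c\exp(-\sqrt{1+|x|^2})$ with $\int_{\R^d} K=1$, let $K_\eps=\eps^{-d}K(\cdot/\eps)$, and write $\bar X:=K_\eps*X$. For $X\ge0$,
\begin{equation}\label{eq:harnack}
\bar X(x+\eps y)\le\exp(|y|)\,\bar X(x),\qquad \eps|\na\bar X|+\eps^2|\na^2\bar X|\le C\bar X .
\end{equation}
We set
\[
\dd_{y,z}(x):=\frac1{\gamma\eps}\,\chi(x+\eps y)\cdot\sigma\chi(x+\eps z),\qquad\text{so that}\qquad e=\int G(z)\,\dd_{0,z}\,dz .
\]
By \eqref{eq:sigma}, $\dd_{y,z}(x)$ satisfies the triangle inequality in $(y,z)$.

\begin{lemma}\label{lem:basic}
With $N=\lfloor|z|\rfloor+1$, we have $\dd_{0,z}(x)\le C\sum_{k=0}^Ne(x+\eps kz/N)$. Hence
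\begin{equation}\label{eq:dbound}
\int\dd_{y,z}\,dx\le C(1+|y-z|)E_\eps(\chi),\qquad\overline{\dd_{y,z}}\le C\exp(2|y|+2|z|)\,\bar e .
\end{equation}
Moreover,
\begin{equation}\label{eq:ubound}
\eps^{-1}|\chi-u|+|\na u|\le Ce,\qquad|\na\bar\chi|+\eps|\na^2\bar\chi|\le C\bar e .
\end{equation}
\end{lemma}
\begin{proof}
For $|z|\le1$, average $\dd_{0,z}\le\dd_{0,y}+\dd_{y,z}$ over $y\in B_1$ to get $\dd_{0,z}(x)\le C(e(x)+e(x+\eps z))$. For general $z$, cut $[0,z]$ into $N$ equal pieces. With \eqref{eq:harnack}, this gives \eqref{eq:dbound}. The first bound in \eqref{eq:ubound} holds because $G_{1/\sqrt2}+|\na G_{1/\sqrt2}|\le CG$. The second follows by writing $\chi=(\chi-u)+u$.
\end{proof}

A partition of $\R^d$ is \emph{$\nu$-flat} if it is constant on each side of some hyperplane with unit normal $\nu$. Constant partitions are included. We measure the deviation from flatness by
\[
\dist_\nu(x):=\inf_{\chi^\flat\ \nu\text{-flat}}\overline{|\chi-\chi^\flat|}(x),\qquad
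\beta_\nu:=\min\{\bar e,\eps^{-1}\dist_\nu\},\qquad\beta:=\inf_\nu\beta_\nu .
\]
These functions satisfy the first inequality in \eqref{eq:harnack}. The next lemma adapts the auxiliary functions of Modica--Mortola and Baldo \cite{B90}. We write $\na_\sigma$ for the gradient on the simplex with respect to $\langle\cdot,\cdot\rangle_\sigma$.

\begin{lemma}\label{lem:Psi}
Let $\delta>0$, and let $c\in\R^P$ satisfy $|c_i-c_j|\le\sigma_{ij}$ for all $i,j$. There is a smooth function $\Psi$ on the simplex, equal to $c_i$ near $\ee_i$, such that for every partition
\begin{equation}\label{eq:Psi}
\frac\gamma\eps|\na_\sigma\Psi(u)|_\sigma^2\le\min\Big\{C\bar e,\ (1+\delta)\frac\eps\gamma|\na u|_\sigma^2+C\beta\Big\}.
\end{equation}
\end{lemma}
\begin{proof}
For a flat partition with phases $i\ne j$, we have $u=\ee_i+U(s)(\ee_j-\ee_i)$. Here $\eps s$ is the signed distance to the interface and $U'(s)=\pi^{-1/2}\exp(-s^2)$. Note that $\int(U')^2=\gamma/2$ and $|\ee_j-\ee_i|_\sigma^2=2\sigma_{ij}$. Choose an even $\eta\in C_c^\infty(\R)$ with $\int\eta=1$ and $0\le\eta\le\sqrt{1+\delta}\,\frac2\gamma(U')^2$, and define $\Psi$ on the edges by
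\[
\Psi\big(\ee_i+U(s)(\ee_j-\ee_i)\big)=c_i+(c_j-c_i)\int_{-\infty}^s\eta .
\]
It is constant near the vertices, so it has a smooth extension whose gradient is tangent to the edges along the edges. For flat partitions we get $|\na_\sigma\Psi(u)|_\sigma\le\sqrt{1+\delta}\,\frac\eps\gamma|\na u|_\sigma$.

Replacing $\chi$ by $\chi^\flat$ changes the bounded quantities $u$ and $\eps\na u$ by at most $C\overline{|\chi-\chi^\flat|}$. This proves the second bound with $\eps^{-1}\dist_\nu$ in place of $\beta$. If $\na_\sigma\Psi(u(x))\ne0$, then $|\chi-u|\ge1/C$ on $B_{\eps/C}(x)$, so $\eps\bar e(x)\ge1/C$ by \eqref{eq:ubound}. This proves the first bound and completes the second.
\end{proof}

For such a function $\Psi$, set $\Xi:=\int_0^1\na_\sigma\Psi(u+sh\dot u)\,ds$. Then
\begin{equation}\label{eq:Xi}
\frac{\Psi(u')-\Psi(u)}h=\langle\Xi,\dot u\rangle_\sigma,\qquad\frac1\eps\int|\Xi-\na_\sigma\Psi(u)|_\sigma^2\,dx\le ChD .
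\end{equation}

\begin{proposition}\label{prop:compact}
In the setting of Theorem \ref{thm:main}, a subsequence of $\chi^\eps(t)$ converges in $L^1$, locally uniformly in $t$, to a partition $\chi^0\in C^{0,1/2}([0,\infty);L^1)$ with volumes $m$ and bounded perimeter.
\end{proposition}
\begin{proof}
By \eqref{eq:diss}, the energies, $hD$ and $\int_0^\infty D\,dt$ are all at most $E_0$. By \eqref{eq:ubound}, $\|\na u\|_{L^1}\le C$ and $\|\chi-u\|_{L^1}\le C\eps$. By \eqref{eq:Psi} and \eqref{eq:Xi}, $\|\Xi\|_{L^2}^2\le C\eps$, hence $\|\Psi(u')-\Psi(u)\|_{L^1}\le Ch\sqrt D$. Taking $c=\sigma_{\min}\ee_i$ and summing over the steps gives
\[\|\chi^\eps(t)-\chi^\eps(s)\|_{L^1}\le C(|t-s|^{1/2}+\eps).\]
The Arzel\`a--Ascoli argument concludes the proof.
\end{proof}

\subsection{$L^2$-estimate on the forcing term}
Let $\Delta_z:=\int_0^1\dd_{-sz,(1-s)z}\,ds$, which is even in $z$. We define the stress tensor $S$ and two related quantities by
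\[
S:=2eI-\int G(z)\,z\otimes z\,\Delta_z\,dz,\qquad a:=2e-\int G(z)\Delta_z\,dz,\qquad M:=\int\na^2G(z)\,\dd_{0,z}\,dz .
\]
By \eqref{eq:dbound}, $|\bar S|+|\bar a|+|\bar M|\le C\bar e$.

Write $X\simeq Y$ if $|\int\zeta(X-Y)|\le C\eps E_\eps(\chi)\|\na\zeta\|_\infty$ for all $\zeta\in C^1(\T)$. Since $\dd_{y,z}$ is the translate of $\dd_{0,z-y}$ by $\eps y$, \eqref{eq:dbound} gives
\begin{equation}\label{eq:simeq}
a\simeq e,\qquad S\simeq eI-M,\qquad\frac\eps\gamma\langle\pa_ku,\pa_lu\rangle_\sigma\simeq M_{kl}.
\end{equation}
For the last relation, note that its left-hand side is $-\iint\pa_kG_{1/\sqrt2}(y)\,\pa_lG_{1/\sqrt2}(z)\,\dd_{y,z}\,dy\,dz$.

In the sense of distributions, $\eps z\cdot\na\Delta_z=\dd_{0,z}-\dd_{-z,0}$. With $w:=e-\frac12\Lambda\cdot\chi$, the forcing term is therefore
\begin{equation}\label{eq:F}
F:=\div S-\na(\Lambda\cdot\chi)=2\na w-\frac2\eps\int G(z)\,z\,\dd_{0,z}\,dz=2\na w-\frac2{\gamma\eps}\sum_i\chi_i\na\phi_i .
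\end{equation}

\begin{proposition}\label{prop:force}
For every partition, every $\ell$ in a fixed bounded set and every $0<\alpha\le1/\eps$,
\[
|\bar F|\le C\big(\alpha^{-1}\bar g+\alpha\,\bar e\big).
\]
\end{proposition}
\begin{proof}
The Fenchel--Young inequality at the point $x+\eps y$, with competitor $\chi(x)$, reads
\[\chi(x)\cdot(\phi(x+\eps y)-\ell)\ge\min_i(\phi_i(x+\eps y)-\ell_i).\]
Since $\min_i(\phi_i-\ell_i)=\gamma\eps(w-\frac h2g)$, this is the same as
\begin{equation}\label{eq:FY}
\frac h2\,g(x+\eps y)\ge w(x+\eps y)-w(x)-\int\big(G(z-y)-G(z)\big)\,\dd_{0,z}(x)\,dz .
\end{equation}
We convolve with $K_\eps$ and expand for $|y|\le1$. By \eqref{eq:harnack} and \eqref{eq:ubound}, $\eps^2|\na^2\bar w|\le C(1+|\ell|)\bar e$. The remainder in the last integral is handled by \eqref{eq:dbound}. We obtain
\[
Ch\bar g\ge\frac\eps2\,y\cdot\bar F-C|y|^2\bar e ,
\]
and we take $y$ of length $\alpha\eps$ in the direction of $\bar F$.
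\end{proof}

\begin{lemma}\label{lem:multiplier}
In the setting of Theorem \ref{thm:main}, $|\Lambda^\eps(t)|^2\le C(1+D^\eps(t))$ for all $t$ and all small $\eps$.
\end{lemma}
\begin{proof}
Suppose $\Lambda\neq0$. The function $\psi=\Lambda\cdot\bar\chi/|\Lambda|$ is bounded by $1$ and has mean zero. Lemma \ref{lem:basic} gives $\|\na\psi\|_{L^1}\le C$ and $\int\psi^2\ge\min_im_i-C\eps$. For a small fixed $r>0$, the field $\xi=\na\Delta^{-1}(G_r*\psi)$ thus satisfies $\|\xi\|_{C^1}\le C$ and $\int\psi\,\div\xi\ge\frac12\min_im_i$. By Proposition \ref{prop:force},
\[
|\Lambda|\int\psi\,\div\xi=\int\bar F\cdot\xi+\int\bar S:\na\xi\le C(\alpha^{-1}D+\alpha+1).
\]
Since $hD\le E_0$, we may take for $\alpha$ a small fixed multiple of $(1+D)^{1/2}$.
\end{proof}

\subsection{Flatness of the transition layer}
This section shows that almost all the energy sits at points where, at scale $\eps$, the partition looks like a single flat interface.

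\begin{proposition}\label{prop:flat}
Assume \eqref{eq:bounded}, and let $\chi'$ be any partition satisfying \eqref{eq:dual}. Then
\[\int\beta\,dx\to0\qquad\text{and}\qquad\frac1\eps\int|\chi'-\chi|\,dx\to0 .\]
\end{proposition}

We first compute $S$ for a $\nu$-flat partition with phases $i\ne j$. Let $G^1$ be the one-dimensional Gaussian. At distance $\eps t$ from the interface, and in units of $\sigma_{ij}/(\gamma\eps)$,
\[e=\int_t^\infty G^1,\qquad\Delta_z=\Big(1-\frac t{|z\cdot\nu|}\Big)_+ .\]
Since $\int_t^\infty s(s-t)G^1(s)\,ds=\int_t^\infty G^1$, we find
\begin{equation}\label{eq:flatS}
S=a\,(I-\nu\otimes\nu),\qquad a\ge0,\qquad\int_\R a(x+s\nu)\,ds=\sigma_{ij}.
\end{equation}
Replacing $\chi$ by $\chi^\flat$ changes $\bar S$, $\bar a$ and $\bar e$ by at most $C\eps^{-1}\overline{|\chi-\chi^\flat|}$. Hence, for every partition and every $\nu$,
\begin{equation}\label{eq:almost}
|\bar S-\bar a\,(I-\nu\otimes\nu)|\le C\beta_\nu,\qquad\bar a\ge-C\beta_\nu .
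\end{equation}

The main observation is that, up to translations, $\nu\cdot S\nu$ is an average of defects in the triangle inequality. Define a measure $\Pi_\nu$ on pairs $(y,z)\in\R^d\times\R^d$ as the product of the following two laws:
\begin{itemize}
\item the normal components $(s,t)=(y\cdot\nu,z\cdot\nu)$ have density $(s+t)G^1(s+t)$ on $(0,\infty)^2$;
\item the components in $\nu^\perp$ are jointly Gaussian, each standard, with cross-covariance $-\frac12I$.
\end{itemize}
Then $\Pi_\nu$ has a positive density on $\{y\cdot\nu>0,\ z\cdot\nu>0\}$. Both marginals have density $G(z)1_{\{z\cdot\nu>0\}}$, and the sum of the two variables has density $(z\cdot\nu)^2G(z)1_{\{z\cdot\nu>0\}}$. Set
\[
\tau_\nu:=2\int\big(\dd_{-y,0}+\dd_{0,z}-\dd_{-y,z}\big)\,d\Pi_\nu=2e-2\int\dd_{-y,z}\,d\Pi_\nu\ \ge0 .
\]
If each $\dd_{y,z}$ is replaced by its translate $\dd_{0,z-y}$, the last expression and $\nu\cdot S\nu$ both become $2e-2\int_{\{z\cdot\nu>0\}}(z\cdot\nu)^2G(z)\dd_{0,z}\,dz$. For $R\ge1$ we have $|K_R(x+y)-K_R(x)|\le R^{-1}\exp(|y|)K_R(x)$. With \eqref{eq:dbound}, this yields
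\begin{equation}\label{eq:tau}
\tau_\nu\simeq\nu\cdot S\nu,\qquad\big|K_{R\eps}*(\bar\tau_\nu-\nu\cdot\bar S\nu)\big|\le\frac CR\,K_{R\eps}*\bar e .
\end{equation}

\begin{lemma}\label{lem:rigid}
For all $\delta,L>0$ there is $\delta'>0$ such that, for every partition of $\R^d$ and all $\eps,x,\nu,\ell$:
\begin{itemize}
\item[(i)] if $\eps\bar\tau_\nu(x)\le\delta'$, then $\dist_\nu(x)\le\delta$;
\item[(ii)] if $\eps\bar e(x)\le\delta'$, then $|G_\eps*\chi-\ee_i|\le\delta$ on $B_{L\eps}(x)$ for some $i$;
\item[(iii)] if $\dist_\nu(x)+|\ell|\le\delta'$ and $\chi'$ satisfies \eqref{eq:dual}, then $\overline{|\chi'-\chi|}(x)\le\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
We may fix $\eps=1$, $x=0$ and $\nu$. In each case we argue by contradiction, along a sequence $\chi_k$ with $\delta'\to0$ which converges weakly-$*$ in $L^\infty$ to a simplex-valued map $\rho$.

(i) The quantity $\bar\tau_\nu(0)$ is the integral of
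\[\sum_{i,j,l}(\sigma_{ij}+\sigma_{jl}-\sigma_{il})\,\chi_i(p)\chi_j(x)\chi_l(p')\]
against a weight in $L^1(\R^{3d})$, which is positive on $\{p\cdot\nu<x\cdot\nu<p'\cdot\nu\}$ and zero elsewhere. It is therefore weakly-$*$ continuous. The coefficients are nonnegative, and positive when $i\ne j\ne l$. Hence $(1-\rho_j(p))\rho_j(x)(1-\rho_j(p'))=0$ for all $j$ and a.e.\ such triple.

It follows that, for a.e.\ $t$, the map $\rho$ equals a fixed vertex a.e.\ on $\{x\cdot\nu<t\}$ or on $\{x\cdot\nu>t\}$. Let $t_-$ be the supremum of the $t$ of the first kind, and $t_+$ the infimum of those of the second kind. Then $t_+\le t_-$, so $\rho$ is a $\nu$-flat partition. Since $|\chi_k|=|\rho|=1$, the convergence is strong in $L^2_{loc}$, and $\dist_\nu(0)\to0$.

(ii) In the same way, $\rho(p)\cdot\sigma\rho(p')=0$ for a.e.\ $p,p'$. So $\rho\equiv\ee_i$ for some $i$, and $G*\chi_k\to\ee_i$ locally uniformly.

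(iii) A subsequence of $\chi_k$ converges in $L^1_{loc}$ to a flat partition $\chi^\flat$, and $\phi_k\to\phi^\flat$ pointwise. At an interior point of phase $i$ of $\chi^\flat$, we have $G*\chi^\flat=s\ee_i+(1-s)\ee_j$ with $s>1/2$. By the triangle inequality, $\phi^\flat_l-\phi^\flat_i\ge(2s-1)\sigma_{il}>0$ for $l\ne i$. Hence $\chi_k'\to\chi^\flat$ a.e.
\end{proof}

Applying (i) with $\delta^2$ in place of $\delta$, we get
\begin{equation}\label{eq:betatau}
\beta_\nu\le\delta\,\bar e+C_\delta\,\bar\tau_\nu\qquad\text{on }\{\eps\bar e\ge\delta\}.
\end{equation}
The complementary set carries little energy.

\begin{lemma}\label{lem:clear}
There is a positive function $\omega$, with $\omega(\delta)\to0$ as $\delta\to0$, such that \eqref{eq:bounded} implies
\[
\limsup_{\eps\to0}\int_{\{\eps\bar e<\delta\}}\zeta\,\bar e\,dx\le\omega(\delta)\int\zeta\,d\mu\qquad\text{for all }\zeta\in C(\T;\R_+).
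\]
\end{lemma}
\begin{proof}
Fix $L$, and let $\eps\bar e(x)<\delta$ with $\delta$ small in terms of $L$. By Lemma \ref{lem:rigid}(ii), there is $i$ such that $\phi_j-\phi_i\ge\sigma_{\min}/2$ on $B_{2L\eps}(x)$ for all $j\ne i$. Since $\ell\to0$, we have $\eps hg\ge1/C$ at every point of this ball where $\chi\ne\ee_i$. Thus
\[\dd_{y,y+z}(x)\le Ch\big(g(x+\eps y)+g(x+\eps y+\eps z)\big)\qquad\text{for }|y|+|z|\le L .\]
As $\bar e=\iint K(y)G(z)\dd_{y,y+z}\,dy\,dz$, we deduce
\[
\int_{\{\eps\bar e<\delta\}}\zeta\bar e\le Ch\|\zeta\|_\infty\int g+\iint_{|y|+|z|>L}K(y)G(z)\Big(\int\zeta\,\dd_{y,y+z}\,dx\Big)dy\,dz .
\]
By Lemma \ref{lem:basic} and Fatou's lemma, the upper limit of the right-hand side is at most $C\int\zeta\,d\mu\,\iint_{|y|+|z|>L}K(y)G(z)(1+|z|)$. The last integral tends to $0$ as $L\to\infty$.
\end{proof}

We will test the equation for $S$ with the following fields, constructed in Appendix \ref{app:collapse}. Their Lipschitz bound is essential, because $S$ is nonnegative only up to the error in \eqref{eq:tau}.

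\begin{lemma}\label{lem:collapse}
Let $A\subset\R^n$ be compact, $n\ge1$. There is a Lipschitz map $\xi:\R^n\to\R^n$ with $\|\xi\|_\infty\le C_n|A|^{1/n}$, such that $\na\xi$ is symmetric with $0\le\na\xi\le I$ a.e., and $1$ is an eigenvalue of $\na\xi$ a.e.\ in $A$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Proposition \ref{prop:force} with $\alpha=1$, together with \eqref{eq:ubound}, gives
\begin{equation}\label{eq:divS}
\sup_\eps\int|\div\bar S|\,dx<\infty .
\end{equation}
The compact set $A=\{x\in[-1,2]^d:\bar e\ge\eps^{-1/2}\}$ has measure at most $C\eps^{1/2}$. The field $\xi$ given by Lemma \ref{lem:collapse} therefore tends to $0$ uniformly. Fix $R\ge1$ and $\eta\in C_c^\infty(\R^d;[0,1])$ equal to $1$ on $[-1,2]^d$. By \eqref{eq:divS},
\[\int_{\R^d}\eta\,(K_{R\eps}*\bar S):\na\xi\,dx\to0 .\]
Let $\tau_*=\inf_\nu\bar\tau_\nu$. By \eqref{eq:tau}, $K_{R\eps}*\bar S\ge K_{R\eps}*(\tau_*-CR^{-1}\bar e)\,I$. Since $\na\xi\ge0$ and $1_A\le\tr\na\xi\le d$, we obtain
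\[
\limsup_{\eps\to0}\int_{\R^d}\tau_*\,(K_{R\eps}*1_A)\,dx\le\frac CR .
\]
If $x\in[0,1]^d$ and $\eps\bar e(x)\ge\delta$, then by \eqref{eq:harnack} the set $A$ contains the ball of radius $\eps\log(\delta\eps^{-1/2})$ around $x$. So $K_{R\eps}*1_A(x)\ge1/2$ for small $\eps$. As $R$ is arbitrary, $\int_{\{\eps\bar e\ge\delta\}}\tau_*\to0$. Now \eqref{eq:betatau} and Lemma \ref{lem:clear} give $\limsup\int\beta\le C(\delta+\omega(\delta))$ for every $\delta$, which is the first claim.

For the second claim, the triangle inequality and \eqref{eq:dual} give
\begin{equation}\label{eq:switch}
\sigma_{\min}1_{\{\chi'\ne\chi\}}\le(\chi+\chi')\cdot\phi\le2\chi\cdot\phi+2|\ell| .
\end{equation}
Hence $|\chi'-\chi|\le C\eps e$ for small $\eps$, and Lemma \ref{lem:clear} bounds the integral of $\eps^{-1}\overline{|\chi'-\chi|}$ over $\{\eps\bar e<\delta\}$. On $\{\eps\bar e\ge\delta\}$, Lemma \ref{lem:rigid}(iii) gives $\eps^{-1}\overline{|\chi'-\chi|}\le\delta\bar e+C_\delta\beta$ for small $\eps$. We conclude as before.
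\end{proof}

\subsection{Proof of Theorem \ref{thm:static}}
\noindent\emph{Step 1: the limit varifold.} By \eqref{eq:divS}, we may assume that $|\div\bar S|\,dx\rightharpoonup\kappa$ and $\bar M\,dx\rightharpoonup b\mu$. By \eqref{eq:simeq}, $b\ge0$, $\bar a\,dx\rightharpoonup\mu$ and $\bar S\,dx\rightharpoonup(I-b)\mu$. By \eqref{eq:almost},
\begin{equation}\label{eq:trace}
|\tr\bar S-(d-1)\bar a|\le C\beta ,
\end{equation}
so Proposition \ref{prop:flat} gives $\tr b=1$. Thus $(\mu,b)$ is a varifold whose first variation is bounded by $\kappa$.

\medskip\noindent\emph{Step 2: rectifiability.} Consider a small ball $B_r$ with $\mu(\pa B_r)=0$, and let $A=\overline{B_r}\cap\{\eps\bar e\ge\delta\}$. Since $|\bar a|\le C\bar e$, Lemma \ref{lem:clear} lets us fix $\delta$, independent of the ball, such that $\liminf\int_A\bar a\ge\frac12\mu(B_r)$.

Let $\pi_k$ be the projection onto $\{x_k=0\}$. By \eqref{eq:harnack}, on any line which meets $A$, the integral of $\bar e$ within $B_{2r}$ is at least $\delta/3$. Hence $\Ha^{d-1}(\pi_kA)\le C\int_{B_{2r}}\bar e$. Let $\xi_k$ be the field of Lemma \ref{lem:collapse} for $\pi_kA$ in the hyperplane $\{x_k=0\}$, and set $\xi=\sum_k\xi_k\circ\pi_k$.

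A unit vector $n$ with $n_k=0$ satisfies $1-(n\cdot\nu)^2\ge\nu_k^2$. Summing over $k$, we see that a.e.\ $(I-\nu\otimes\nu):\na\xi\ge1_A$ for all unit vectors $\nu$. By \eqref{eq:almost},
\[\bar S:\na\xi\ge\bar a\,1_A-C\beta .\]
We multiply by a cutoff function between $B_r$ and $B_{2r}$, integrate by parts and let $\eps\to0$:
\[
\mu(B_r)\le C\,\mu(B_{3r})^{\frac1{d-1}}\big(r^{-1}\mu(B_{3r})+\kappa(B_{3r})\big).
\]
By approximation from inside, this holds for all small $r$.

At $\mu$-a.e.\ center, $\kappa(B_r)=O(\mu(B_r))$ and $\liminf_{r\to0} r^{-d}\mu(B_r)>0$. The second property provides arbitrarily small radii with $\mu(B_{3r})\le3^{d+1}\mu(B_r)$. Along them, $\mu(B_{3r})\ge r^{d-1}/C$. By Allard's theorem, the varifold is rectifiable and $b=\nu\otimes\nu$.

\medskip\noindent\emph{Step 3: blow-up.} At $\mu$-a.e.\ point $x_0$, the measure $\mu$ has a tangent plane $\nu_0^\perp$ with multiplicity $\theta>0$, the field $b$ is approximately continuous, and $\kappa(B_r(x_0))=O(r^{d-1})$. Since $|\na\chi^0|\le C\mu$ by \eqref{eq:ubound}, we may also assume that the blow-up $\chi^\infty$ of $\chi^0$ at $x_0$ is $\nu_0$-flat. We choose coordinates $x=(x',x_d)$ with $x_0=0$ and $\nu_0^\perp=\{x_d=0\}$.

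Our quantities are covariant under $\chi\mapsto\chi(r\,\cdot)$, $\eps\mapsto\eps/r$. Before rescaling, $\bar\tau_{\nu_0}dx\rightharpoonup(1-\nu_0\cdot b\nu_0)\mu$ by \eqref{eq:tau}. A diagonal argument thus gives a new sequence, still indexed by $\eps\to0$, such that in a neighborhood of the closure of $Q=(-1,1)^d$:
\begin{itemize}
\item $\bar e\,dx$ and $\bar a\,dx$ converge weakly to $\theta\Ha^{d-1}\llcorner\{x_d=0\}$, and $\div\bar S$ is bounded in $L^1$;
\item $\bar\tau_{\nu_0}\to0$ and $G_\eps*\chi\to\chi^\infty$ in $L^1$;
\item $\limsup\int_{Q\cap\{\eps\bar e<\delta\}}\bar e\le C\theta\omega(\delta)$ for all $\delta\in\{1/2,1/3,\dots\}$.
\end{itemize}
By \eqref{eq:betatau}, $\int_Q\beta_{\nu_0}\to0$.

Take $\eta\in C_c^\infty(Q;[0,1])$ equal to $1$ on $Q/2$, and set $p(x')=\int\eta\,\bar a\,dx_d$. We integrate the first $d-1$ components of $\div(\eta\bar S)$ in $x_d$ and use \eqref{eq:almost}. This gives $\na p=\div X+Y$ in $\R^{d-1}$, where $X,Y$ are smooth and supported in a fixed compact set, $X\to0$ in $L^1$, and $Y$ is bounded in $L^1$. Convolving with the fundamental solution of the Laplacian,
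\[p=\Delta^{-1}\div\div X+\Delta^{-1}\div Y .\]
The first term tends to $0$ in distributions, and also in measure by the weak $(1,1)$ Calder\'on--Zygmund estimate. The second term is precompact in $L^1_{loc}$. Since $p\to\theta\eta(\cdot,0)$ in distributions, this convergence also holds in measure.

\medskip\noindent\emph{Step 4: counting the layers.} Fix a small $\delta$ as above, and let $J=(-1,1)$. By Chebyshev's inequality, there are points $x'_\eps\in(-\frac12,\frac12)^{d-1}$ with $p(x'_\eps)\to\theta$ such that, on the segment $\{x'_\eps\}\times J$ and for small $\eps$,
\begin{gather*}
\int_J\big(\beta_{\nu_0}+|G_\eps*\chi-\chi^\infty|\big)+\int_{J\setminus\frac14J}\bar e\to0,\qquad
\int_J\bar e\le C\theta,\qquad\int_{J\setminus Z}\bar e\le C\theta\omega(\delta).
\end{gather*}
Here $Z=\{t\in J:\eps\bar e(x'_\eps,t)\ge\delta\}$. By \eqref{eq:harnack}, $Z$ lies in $\frac13J$ and is covered by a bounded number of intervals of length $\eps$. Along a subsequence, there are thus points $t_1<\dots<t_N$ in $Z$, with $N\ge0$ fixed and $(t_{k+1}-t_k)/\eps\to\infty$, such that the intervals $I_k=(t_k-L\eps,t_k+L\eps)$ cover $Z$ for every large fixed $L$.

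Again by \eqref{eq:harnack}, $\eps\beta_{\nu_0}(x'_\eps,t_k)\to0$, whereas $\eps\bar e(x'_\eps,t_k)\ge\delta$. Along a further subsequence, $\chi((x'_\eps,t_k)+\eps\,\cdot)$ therefore converges in $L^1_{loc}$ to a nonconstant $\nu_0$-flat partition $\chi^{(k)}$.

By Lemma \ref{lem:rigid}(ii), $G_\eps*\chi$ is within $1/4$ of a vertex on $J\setminus Z$. By continuity, this vertex is constant on each component of $J\setminus\bigcup_kI_k$. Taking $L$ large, we find phases $i_0,\dots,i_N$ such that $\chi^{(k)}$ has lower phase $i_{k-1}$ and upper phase $i_k$. The phases $i_0$ and $i_N$ are the lower and upper phases of $\chi^\infty$.

By \eqref{eq:flatS}, $\int_{I_k}\bar a\to\sigma_{i_{k-1}i_k}$ as $\eps\to0$ and then $L\to\infty$. Since $|\bar a|\le C\bar e$, we conclude that
\[\Big|\theta-\sum_{k=1}^N\sigma_{i_{k-1}i_k}\Big|\le C\theta\omega(\delta).\]
These sums take finitely many values in any bounded interval, so \eqref{eq:chain} follows as $\delta\to0$.\qed

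\subsection{End of the proof of Theorem \ref{thm:main}}
\noindent\emph{Step 1: limits.} Let $r(t):=\eps\int|\dot\chi|\,dx$. The first inequality in \eqref{eq:switch} and the minimality of $\chi'$ give $r\le C$. For each $N$, Lemma \ref{lem:multiplier} and Proposition \ref{prop:flat} show that $r+\int\beta\,dx\to0$ uniformly on $\{t:D^\eps(t)\le N\}$. Indeed, any sequence of such times has a subsequence which satisfies \eqref{eq:bounded}. The remaining times have measure at most $E_0/N$. Hence
\begin{equation}\label{eq:small}
r+\int\beta\,dx\to0\qquad\text{in }L^2(0,T)\text{ for all }T.
\end{equation}

Along a subsequence, Proposition \ref{prop:compact} applies, the monotone functions $E_\eps(\chi^\eps(t))$ converge everywhere, and $\Lambda^\eps\rightharpoonup\Lambda$. We may also assume that, as measures on $(0,\infty)\times\T$,
\[
e\rightharpoonup\mu=\mu_t\,dt,\qquad M\rightharpoonup b\mu,\qquad g\rightharpoonup\mathcal G,\qquad q\rightharpoonup\mathcal Q .
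\]
Then $\mu_t(\T)=E(t)$ for a.e.\ $t$, and \eqref{eq:diss} gives
\begin{equation}\label{eq:GQ}
(\mathcal G+\mathcal Q)\big((t_1,t_2)\times\T\big)\le E(t_1)-E(t_2).
\end{equation}
By \eqref{eq:simeq}, \eqref{eq:trace} and \eqref{eq:small}, we have $b\ge0$ and $\tr b=1$. In the sense of distributions,
\[
F\to F^0:=\div((I-b)\mu)-\na(\Lambda\cdot\chi^0).
\]

The Lipschitz function $\min_i(\phi_i-\ell_i)=\gamma\eps(w-\frac h2g)$ has gradient $\sum_i\chi'_i\na\phi_i$ a.e. So \eqref{eq:F} gives
\begin{equation}\label{eq:f}
f:=\frac\eps\gamma\sum_i\dot\chi_i\na\phi_i=F-h\na g\to F^0 .
\end{equation}
Moving one convolution with $G_{\eps/\sqrt2}$ across a test function $\zeta$, and using $|\na u|\le C/\eps$, we also get
\begin{equation}\label{eq:f2}
\Big|\int\zeta\Big(f+\frac\eps\gamma\langle\dot u,\na u\rangle_\sigma\Big)dx\Big|\le Cr\|\na\zeta\|_\infty .
\end{equation}

\medskip\noindent\emph{Step 2: lower bounds on the dissipation.} We claim that for all $\xi\in\R^d$, all $s\in\R$ and all $c$ as in Lemma \ref{lem:Psi},
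\begin{align}
\mathcal G&\ge\xi\cdot F^0-\tfrac12(\xi\cdot b\xi)\,\mu,\label{eq:G}\\
\mathcal Q&\ge\xi\cdot F^0+s\,(\pa_t+\xi\cdot\na)(c\cdot\chi^0)-\tfrac12(\xi\cdot b\xi+s^2)\,\mu\label{eq:Q}
\end{align}
in the sense of distributions.

For \eqref{eq:G}, take $y=\eps\xi/2$ in \eqref{eq:FY}, multiply by $2/h$, and expand $G(z-y)$ to second order. The left-hand side is $g(\cdot+h\xi)$. The right-hand side is $\xi\cdot F-\frac12\xi\cdot M\xi$, up to an error which is $O(\eps)$ against smooth test functions. Here we used \eqref{eq:dbound} and $h\|w\|_{L^1}\le C\eps$.

For \eqref{eq:Q}, expand $\frac\eps{2\gamma}|\dot u+\xi\cdot\na u-s\frac\gamma\eps\Xi|_\sigma^2\ge0$:
\[
q\ge-\frac\eps\gamma\langle\dot u,\xi\cdot\na u\rangle_\sigma+s\langle\Xi,\dot u\rangle_\sigma+s\langle\Xi,\xi\cdot\na u\rangle_\sigma-\frac\eps{2\gamma}|\xi\cdot\na u|_\sigma^2-\frac{s^2\gamma}{2\eps}|\Xi|_\sigma^2 .
\]
The first term converges to $\xi\cdot F^0$ by \eqref{eq:small}, \eqref{eq:f} and \eqref{eq:f2}. Since $\Psi(u)\to c\cdot\chi^0$ in $L^1_{loc}$, the second converges to $s\pa_t(c\cdot\chi^0)$ by \eqref{eq:Xi}. The fourth converges to $-\frac12(\xi\cdot b\xi)\mu$ by \eqref{eq:simeq}.

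By \eqref{eq:Xi} and the Cauchy--Schwarz inequality, we may replace $\Xi$ by $\na_\sigma\Psi(u)$ in the other two terms. The third term then converges to $s\xi\cdot\na(c\cdot\chi^0)$. By \eqref{eq:Psi} and \eqref{eq:small}, the fifth is at least $-\frac12s^2(1+\delta)\mu$ in the limit. Letting $\delta\to0$ proves \eqref{eq:Q}.

\medskip\noindent\emph{Step 3: curvature and velocity.} Inequality \eqref{eq:G} shows that $F^0$ is a measure. Letting $|\xi|\to\infty$ shows that it has no singular part with respect to $\mu$, so $F^0=v\mu$. In the same way, \eqref{eq:Q} with $\xi=0$ shows that $\pa_t\chi^0$ is a measure and $\pa_t\chi^0\ll\mu$.

Replacing $(\xi,s)$ by $(N\xi,Ns)$ in \eqref{eq:Q} and letting $N\to\infty$, we get $|\na(c\cdot\chi^0)|\le\mu$. With $c=\sigma\ee_j$, this gives $\mu_t\ge\sigma_{ij}\Ha^{d-1}\llcorner\Sigma_{ij}(t)$ for a.e.\ $t$.

At $\mu$-a.e.\ point, \eqref{eq:G} and \eqref{eq:Q} hold for the densities with respect to $\mu$, first for rational and then for all $(\xi,s)$. Since $b\le I$, it follows that $v$ lies in the range of $b$ and that
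\begin{equation}\label{eq:half}
\frac{d\mathcal G}{d\mu}\ge\frac12|v|^2,\qquad\frac{d\mathcal Q}{d\mu}\ge\frac12|v|^2 .
\end{equation}
So $v\in L^2(\mu)$, and for a.e.\ $t$ the varifold $(\mu_t,b)$ has mean curvature $H=v+d\na(\Lambda\cdot\chi^0)/d\mu$, with $|H|\le|v|+C|\Lambda|$. Together with Allard's theorem, this proves (B). It also shows that $v$ is the field defined in (C), and that $v$ is normal on $\Sigma(t)$.

Let $\mathcal J$ be the jump set of $\chi^0\in BV_{loc}((0,\infty)\times\T)$, with unit normal $n=(n_t,n_x)$. We have shown that $\Ha^d\llcorner\mathcal J\ll\mu$. By the coarea formula, a.e.\ time slice of $\mathcal J\cap\{n_x=0\}$ is $\Ha^{d-1}$-null. As $\mu_t\ll\Ha^{d-1}$, this set is $\mu$-null, hence $\Ha^d$-null. Thus $V:=-n_tn_x/|n_x|^2$ is a normal velocity, and (A) is proved.

\medskip\noindent\emph{Step 4: the law of motion.} On $\Sigma_{ij}(t)$, take $c=\sigma\ee_j$. The densities of $\na(c\cdot\chi^0)$ and $\pa_t(c\cdot\chi^0)$ are then $\vartheta\nu_i$ and $-\vartheta V\cdot\nu_i$. The choice $\xi=v+s\vartheta\nu_i$ in \eqref{eq:Q} gives
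\[
\frac{d\mathcal Q}{d\mu}\ge\frac12|v|^2+s\,\vartheta\,(v-V)\cdot\nu_i-\frac12(1-\vartheta^2)s^2\qquad\text{for all }s\in\R .
\]
Where $\vartheta=1$, this forces $V=v$, which is (C.i). Where $0<\vartheta<1$, we maximize in $s$. With \eqref{eq:half} and \eqref{eq:GQ}, we obtain \eqref{eq:EDI}.\qed

\subsection{End of the proof of Theorem \ref{thm:two}}
We start by localizing \eqref{eq:diss}.

\begin{lemma}\label{lem:local}
For any $P$ and any $\zeta\in C^2(\T)$,
\[
\int\zeta\,\dot e=\int\na\zeta\cdot f-\int\zeta\,(g+q)+\Lambda\cdot\int\zeta\,\dot\chi+O\big(r\|\na^2\zeta\|_\infty\big).
\]
\end{lemma}
\begin{proof}
We multiply the identity
\[\gamma\eps\,\dot e=\dot\chi\cdot\phi+\chi\cdot\sigma G_\eps*\dot\chi+h\,\dot\chi\cdot\sigma G_\eps*\dot\chi\]
by $\zeta$ and integrate. In the second term we move the convolution and use
\[\sigma G_\eps*(\zeta\chi)=\zeta\phi+\eps^2\na\zeta\cdot\na\phi+O(\eps^2\|\na^2\zeta\|_\infty).\]
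The third term and $-h\int\zeta|\dot u|_\sigma^2$ are both double integrals of $hG_\eps(x-y)\,\dot\chi(x)\cdot\sigma\dot\chi(y)$. Their respective weights are $\frac12(\zeta(x)+\zeta(y))$ and $(G_{\eps/2}*\zeta)(\frac{x+y}2)$, which differ by at most $C(\eps^2+|x-y|^2)\|\na^2\zeta\|_\infty$. Since $h|\dot\chi|\le2$, both errors are $O(\eps r\|\na^2\zeta\|_\infty)$. We divide by $\gamma\eps$ and use $\frac2{\gamma\eps}\dot\chi\cdot\phi=-g+\Lambda\cdot\dot\chi$.
\end{proof}

The work of the multiplier has to be estimated at each single step, because $\Lambda^\eps$ may oscillate in time. The difficulty is that $q$ controls only the convolution $\dot u$ of $\dot\chi$.

\begin{lemma}\label{lem:work}
If $P=2$ and $\eps$ is small, then
\[\Big|\int\zeta\dot\chi\Big|\le C(1+D)^{1/2}\|\zeta\|_\infty+Cr\|\na\zeta\|_\infty .\]
\end{lemma}
\begin{proof}
Let $\rho=G_\eps*\chi_1$. We split $\int\zeta\dot\chi_1$ according to $1=4\rho(1-\rho)+(2\rho-1)^2$.

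The identity $G_\eps(x-p)G_\eps(x-p')=G_{\sqrt2\eps}(p-p')\,G_{\eps/\sqrt2}(x-\frac{p+p'}2)$ shows that
\[
\rho(1-\rho)=G_{\eps/\sqrt2}*\psi,\qquad\psi(x):=\int G_{\sqrt2\eps}(z)\,\chi_1(x+\tfrac z2)\,\chi_2(x-\tfrac z2)\,dz .
\]
Here $0\le\psi\le1$, and $\int\psi\le C\eps$ by \eqref{eq:dbound}. Therefore
\[
\Big|\int\zeta\dot\chi_1\,\rho(1-\rho)\Big|\le\Big|\int\zeta\,\psi\,\dot u_1\Big|+Cr\|\na\zeta\|_\infty\le C\sqrt D\,\|\zeta\|_\infty+Cr\|\na\zeta\|_\infty .
\]

Next, $\phi_2-\phi_1=\sigma_{12}(2\rho-1)$, and $\frac12\gamma\eps g=|\phi_2-\phi_1-\ell_2+\ell_1|\,|\dot\chi_1|$. Hence
\[\int(2\rho-1)^2|\dot\chi_1|\le C\eps D+C|\Lambda|r .\]
We conclude with $\eps^2D\le C$, $r\le C$ and Lemma \ref{lem:multiplier}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
By \eqref{eq:F} and \eqref{eq:f}, $|\int\na\zeta\cdot f|\le C(1+|\Lambda^\eps|)\|\na^2\zeta\|_\infty$. Lemmas \ref{lem:multiplier}, \ref{lem:local} and \ref{lem:work} then show that $t\mapsto\int\zeta\,d\mu^\eps_t$ has uniformly bounded variation on $[0,T]$, for each $\zeta\in C^2(\T)$. Helly's theorem and a diagonal argument give $\mu^\eps_t\rightharpoonup\mu_t$ for all $t$.

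By Fatou's lemma, $\liminf_\eps D^\eps(t)<\infty$ for a.e.\ $t$. For such $t$, Lemma \ref{lem:multiplier} shows that \eqref{eq:bounded} holds along a subsequence. Theorem \ref{thm:static} then gives (A).

In particular $b=\nu\otimes\nu$, so $v$ is normal $\mu$-a.e. For $\zeta\in C^\infty_c((0,T)\times\T)$, we apply Lemma \ref{lem:local} to $\zeta(t,\cdot)$ and integrate in time. By \eqref{eq:small}, \eqref{eq:f} and Lemma \ref{lem:work},
\[
\Big|\int(\pa_t\zeta+v\cdot\na\zeta)\,d\mu\Big|\le C\|\zeta\|_\infty\limsup_{\eps\to0}\int_0^T(1+D^\eps)\,dt .
\]
By density, this proves \eqref{eq:L2flow}.

It remains to show that $V=v$, and we argue as in \cite{MR08}. Let $X=(1,v)$ and $\lambda=\Ha^d\llcorner\mathcal J$. By \eqref{eq:L2flow}, the space-time divergence of $X\mu$ is a Radon measure. At $\lambda$-a.e.\ point, its mass in a ball of radius $s$ is $O(s^d)$. At $\lambda$-a.e.\ point, the blow-ups of $X\mu$ at the scaling $s^{-d}$ also converge to $\frac{d\mu}{d\lambda}X\,\Ha^d\llcorner n^\perp$, where $\frac{d\mu}{d\lambda}>0$ because $\lambda\ll\mu$.

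The divergences of these blow-ups have local mass $O(s)$, so the limit is divergence free. This means that $X\cdot n=0$, that is $n_t+v\cdot n_x=0$. Since $v$ is parallel to $n_x$, we get $V=v$.
\end{proof}

\begin{remark}
The assumption $P=2$ was needed only to estimate the work of the multiplier. If the constraint is dropped from \eqref{eq:scheme}, then $\ell=0$, and Lemmas \ref{lem:multiplier} and \ref{lem:work} are not needed. The proof above then applies for all $d$ and $P$. It gives rectifiable measures $\mu_t$ with multiplicity \eqref{eq:chain}, and $V=H$ on $\Sigma(t)$. By Lemma \ref{lem:local} and \eqref{eq:half},
\[\pa_t\mu+\div(H\mu)=-(\mathcal G+\mathcal Q)\le-|H|^2\mu ,\]
which is Brakke's inequality in distributional form.
\end{remark}

\appendix
\section{Proof of Proposition \ref{prop:wp}}\label{app:wp}
The concave function $\ell\mapsto\ell\cdot m+\int\min_i(\phi_i-\ell_i)$ is invariant under the addition of multiples of $(1,\dots,1)$, and tends to $-\infty$ at infinity in $m^\perp$. So it has a global maximizer $\ell\in m^\perp$.

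For $I\subset\{1,\dots,P\}$, let $\Omega_I$ be the set where the minimizing indices are exactly those in $I$. Maximality gives $y\cdot m\le\sum_I|\Omega_I|\max_{i\in I}y_i$ for all $y\in\R^P$. This means that $m\in\sum_I|\Omega_I|\,\mathrm{conv}\{\ee_i:i\in I\}$. Splitting each $\Omega_I$ accordingly, we get a partition with volumes $m$ which satisfies \eqref{eq:dual}. It solves \eqref{eq:scheme}, and by comparison every other solution satisfies \eqref{eq:dual} too.

Every phase is present, so $|\ell_i-\ell_j|\le\max_{k,l}\sigma_{kl}$, which bounds $\ell$. Finally,
\[\gamma\eps\big(E_\eps(\chi')-E_\eps(\chi)\big)=2h\int\dot\chi\cdot\phi-h^2\int|\dot u|_\sigma^2 ,\]
and \eqref{eq:diss} follows because $\int\dot\chi=0$.\qed

\section{Proof of Lemma \ref{lem:collapse}}\label{app:collapse}
We may assume that $|A|>0$. Let $B$ be the closed ball centered at $0$ with $|B|=|A|$, and let $B'$ be a closed ball containing $A+B$. Let $\mathcal K$ be the set of nonnegative measures on $B'$ with mass $|A|$. It is convex and weakly-$*$ compact.

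Let $\rho\in\mathcal K$. By Brenier's theorem \cite{B91}, there is a unique continuous convex function $\varphi$ on $B$, with $\varphi(0)=0$, whose gradient pushes $1_B\,dy$ forward to $\rho$. Its Lipschitz constant is bounded in terms of $B'$. Set
\[
\psi(p):=\max_{y\in B}\big(p\cdot y-\varphi(y)\big),\qquad J:=(\mathrm{id}+\pa\psi)^{-1},\qquad\xi:=\mathrm{id}-J .
\]
Thus $J(x)$ is the minimizer of $p\mapsto\psi(p)+\frac12|p-x|^2$. The minimum value is the Moreau envelope of $\psi$, a convex function whose gradient is $\xi$ and is $1$-Lipschitz. Hence $\na\xi$ is symmetric with $0\le\na\xi\le I$ a.e. Also $\xi(x)\in\pa\psi(J(x))\subset B$, which is the required uniform bound.

The map $\rho\mapsto J_\#(1_A\,dx)$ sends $\mathcal K$ to itself, and it is continuous. Indeed, let $\rho_k\rightharpoonup\rho$. Compactness, the a.e.\ convergence of gradients of converging convex functions, and uniqueness show that $\varphi_k\to\varphi$ uniformly. Then $\psi_k\to\psi$ uniformly and $J_k\to J$ pointwise. By the Schauder--Tychonoff theorem, we can choose $\rho$ such that $\rho=J_\#(1_A\,dx)$.

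Let $N$ be the set of points of the compact set $J(A)$ at which $\psi$ is differentiable. For $p\in N$, the preimage $J^{-1}(p)$ is the single point $p+\na\psi(p)$, which must lie in $A$. The Monge--Amp\`ere measure of a sum of convex functions dominates the sum of their Monge--Amp\`ere measures \cite[Chapter 2]{F17}. Therefore
\[
\rho(N)=|J^{-1}(N)|=\big|\pa(\psi+\tfrac12|\cdot|^2)(N)\big|\ge|\pa\psi(N)|+|N| .
\]
On the other hand, $\na\varphi(y)=p$ implies $y\in\pa\psi(p)$, so $\rho(N)\le|\pa\psi(N)|<\infty$. Hence $|N|=0$, and so $|J(A)|=0$. By the area formula, $\det(I-\na\xi)=\det\na J=0$ a.e.\ in $A$.\qed

\end{document}
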